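\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[The noncommutative Chacon--Ornstein theorem]{The noncommutative Chacon--Ornstein ratio ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Chacon--Ornstein theorem for every positive contraction $T$ of the $L_1$-space of a finite von Neumann algebra. If $f,g\ge0$ are integrable and $g$ has full support, then
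$\sum_{j<n}T^jf=h\big(\sum_{j<n}T^jg\big)h+o\big(\sum_{j<n}T^jg\big)$
bilaterally almost uniformly, for an explicit positive measurable operator $h$. No invariant state, $L_\infty$-bound, complete positivity or dilation is assumed. We also treat superadditive sequences, and give a version for conservative maps on algebras without a trace.
\end{abstract}

\maketitle

\section{Introduction and main result}

Let $T$ be a positive linear contraction of $L_1(X,\mu)$, where $(X,\mu)$ is a probability space, and put $S_n=\sum_{j=0}^{n-1}T^j$. The averages $S_nf/n$ can diverge. The pointwise theorem which survives in this generality was found by Chacon and Ornstein \cite{CO}.

\begin{theorem}[Chacon--Ornstein]\label{thm:CO}
If $f,g\in L_1(X,\mu)$ and $g>0$ almost everywhere, then $S_nf/S_ng$ converges almost everywhere to a finite limit.
\end{theorem}

This contains the ergodic theorems of Birkhoff, Hopf and Hurewicz. Akcoglu and Sucheston \cite{AS} extended it to superadditive sequences, thereby including Kingman's theorem; see \cite[Chapter~3]{Kr}.

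On von Neumann algebras, individual ergodic theorems were proved by Lance \cite{La}, Yeadon \cite{Ye}, Goldstein \cite{Go} and Junge and Xu \cite{JX}, and subadditive ones by Jajte \cite{Ja} and Goldstein and Grabarnik \cite{GG}. These results need an invariant or subinvariant state or trace. The recent preprint \cite{Ak} treats arbitrary positive contractions of $L_p$ for $1<p<\infty$. At the endpoint $p=1$ we know of no noncommutative ratio theorem, and endpoint theorems for Markov operators cannot be taken for granted. Ghorui, Mondal and Ray \cite{GMR} have shown that Rota's theorem fails in noncommutative $L(\log L)^\alpha$ for $1\le\alpha<2$. Hong and Ricard \cite{HR} have shown that one-sided almost uniform convergence of ergodic averages fails in $L_p$ for $p<2$. We prove that the Chacon--Ornstein theorem does hold.

Let $\M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. To compare two sequences of operators, we compress both by the same large projection. For self-adjoint measurable $y_n$ and positive measurable $s_n$, we write $y_n=o(s_n)$ if for every $\eps>0$ there is a projection $e\in\M$ with $\tau(1-e)<\eps$ such that, for every $\delta>0$,
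\begin{equation}\label{eq:littleo}
-\delta\,es_ne\le ey_ne\le\delta\,es_ne\qquad\text{for all large }n.
\end{equation}
For $s_n=1$ this is bilateral almost uniform (b.a.u.) convergence to zero. For abelian $\M$ and $s_n>0$ it says that $y_n/s_n\to0$ almost everywhere.

\begin{theorem}\label{thm:main}
Let $T$ be a positive contraction of $L_1(\M,\tau)$, and let $f,g\in L_1(\M,\tau)_+$, where $g$ has support $1$. There is a positive measurable operator $h$ such that
\begin{equation}\label{eq:main}
S_nf=h\,(S_ng)\,h+o(S_ng).
\end{equation}
If $T$ is conservative and ergodic, then for every $\eps>0$ there is a projection $e$ with $\tau(1-e)<\eps$ and
\begin{equation}\label{eq:ergodic}
\Big\|\big(e(S_ng)e\big)^{-1/2}\,\big(e(S_nf)e\big)\,\big(e(S_ng)e\big)^{-1/2}-\frac{\tau(f)}{\tau(g)}\,e\Big\|_\infty\longrightarrow0 .
\end{equation}
\end{theorem}

The operator $h$ is given by \eqref{eq:h}. For abelian $\M$ we recover Theorem~\ref{thm:CO}, with limit $h^2$. If $T1=1$ and $g=1$, we recover Yeadon's theorem for such maps: $S_nf/n\to h^2$ b.a.u. The case $T=\mathrm{id}$, where $hgh=f$, shows that $h$ need not be central.

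Our second result is the noncommutative Akcoglu--Sucheston theorem. For $T1=1$ and $g=1$ it is Kingman's theorem in $L_1$ for all positive unital trace-preserving maps.

\begin{theorem}\label{thm:super}
Let $T$ and $g$ be as above, and assume $\tau\circ T=\tau$. Let $F_n\in L_1(\M,\tau)_+$ satisfy
\[
F_{n+m}\ge F_n+T^nF_m\quad(n,m\ge1),\qquad \sup_n\tau(F_n)/n<\infty .
\]
Then $F_n=h\,(S_ng)\,h+o(S_ng)$ for some positive measurable operator $h$.
\end{theorem}

The terminology is explained in Section~\ref{sec:prelim}. The proofs have three steps.

\begin{itemize}
\item \emph{Finite time intervals.} Hopf's lemma gives a projection $e$ with $e(S_nf)e\le\lambda\,e(S_ng)e$ for finitely many $n$. This condition does not pass to weak limits of projections, because $e$ occurs quadratically on both sides. We therefore work on finite intervals throughout, and intersect infinitely many projections only after the trace of their complements has been made summable.

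\item \emph{Sweeping on the conservative part.} A projection $C$ carries the recurrent part of the dynamics. Mass enters $C$ through off-diagonal corners, so the classical decomposition by first entrance time is not available. We replace it by a weighted norm, in which mass that remains outside $C$ tends to zero. Duality in this norm gives
\[
\pm S_n(f-\widehat f\,)\le u+S_nr,
\]
where $\widehat f$ is invariant data attached to $f$, the operator $u$ does not depend on $n$, and $r$ is small.

\item \emph{Gluing.} On $1-C$ the sums converge. The off-diagonal corners are negligible compared with $S_ng$, and on each diagonal corner $h$ solves an equation $hyh=x$.
\end{itemize}

\noindent\textbf{Organization of the paper.} Section~\ref{sec:prelim} sets up a calculus for \eqref{eq:littleo}. Section~\ref{sec:max} contains the maximal inequality and the sweeping lemma, and Section~\ref{sec:hopf} the decomposition of the algebra. Section~\ref{sec:cons} treats the conservative part, and Section~\ref{sec:glue} completes the proofs. Section~\ref{sec:last} discusses algebras without a trace, recent preprints, and what we leave open.

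\section{Preliminaries}\label{sec:prelim}

Unless we say otherwise, $(\M,\tau)$ is as in the introduction. The closed densely defined operators affiliated with $\M$ form a $*$-algebra $L_0(\M)$. Its operations are continuous for convergence in measure, and its positive cone is closed; see \cite{FK}. A positive element with support $p$ is invertible in $L_0(p\M p)$, and negative powers are taken in that corner. We identify $L_1(\M)$ with $\M_*$ by $f(a)=\tau(fa)$. The notation $\pm x\le y$ stands for both inequalities.

We fix $T$ and $g$ as in Theorem~\ref{thm:main}, and write
\[
P=T^*:\M\to\M,\qquad \sigma_n=S_ng .
\]
The map $P$ is normal and positive, and $P1\le1$.

\begin{definition}
The contraction $T$ is \emph{conservative} if every $a\in\M_+$ with $Pa\le a$ satisfies $Pa=a$. It is \emph{ergodic} if every fixed point of $P$ is a scalar.
\end{definition}

We use two inequalities for a positive unital map $\Phi$. Kadison's inequality \cite{Ka} says that $\Phi(a)^2\le\Phi(a^2)$ for $a=a^*$. Choi's inequality \cite{Ch}, for the operator monotone and operator concave function $\phi(t)=t/(1+t)$, says that
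\begin{equation}\label{eq:choi}
\Phi(\phi(a))\le\phi(\Phi(a)),\qquad a\ge0 .
\end{equation}
Since $\phi(0)=0$, this also holds when $\Phi(1)\le1$: extend $\Phi$ to a unital map on $\M\oplus\mathbb C$.

If $C$ is a projection, $D=1-C$, $x\ge0$ and $t>0$, then
\begin{equation}\label{eq:off}
\pm(CxD+DxC)\le t\,CxC+t^{-1}DxD .
\end{equation}
For $x,y\in L_0(p\M p)_+$, where $y$ has support $p$, the operator
\[
q(x,y)=y^{-1/2}\big(y^{1/2}xy^{1/2}\big)^{1/2}y^{-1/2}
\]
is positive and satisfies $q(x,y)\,y\,q(x,y)=x$.

\begin{definition}
For sequences of self-adjoint $y_n$ and positive $s_n$ in $L_0(\M)$, and for $\lambda>0$, put
\[
\nu_\lambda(y_n\,|\,s_n)=\lim_{L\to\infty}\,\sup_{R\ge L}\,\inf\big\{\tau(1-e):\ \pm ey_ne\le\lambda\,es_ne\ \text{ for }L\le n\le R\big\},
\]
where $e$ ranges over projections. The supremum is nonincreasing in $L$, so the limit exists. We write $y_n=O(s_n)$ if $\nu_\lambda(y_n\,|\,s_n)\to0$ as $\lambda\to\infty$. A single operator is regarded as a constant sequence.
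\end{definition}

\begin{proposition}\label{prop:calc}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\pm y_n\le y'_n$ and $s_n'\le s_n$ for large $n$, then $\nu_\lambda(y_n|s_n)\le\nu_\lambda(y_n'|s_n')$.
\item We have
\begin{align*}
\nu_{\lambda+\lambda'}(y_n+y_n'|s_n)&\le\nu_\lambda(y_n|s_n)+\nu_{\lambda'}(y_n'|s_n),\\
\nu_{\lambda\lambda'}(y_n|s_n')&\le\nu_\lambda(y_n|s_n)+\nu_{\lambda'}(s_n|s_n').
\end{align*}
\item For $k\in L_0(\M)$, we have $\nu_\lambda(k^*y_nk\,|\,k^*s_nk)\le\nu_\lambda(y_n|s_n)$.
\item If $x=x^*$ and $v\ge0$ lie in $L_0(p\M p)$ and $v$ has support $p$, then
\[
\nu_\lambda(x|v)\le\tau\big(1_{(\lambda,\infty)}(|v^{-1/2}xv^{-1/2}|)\big).
\]
In particular $x=O(v)$.
\item We have $y_n=o(s_n)$ if and only if $\nu_\lambda(y_n|s_n)=0$ for every $\lambda>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is clear, and (ii) follows from $\tau(1-e\wedge e')\le\tau(1-e)+\tau(1-e')$.

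For (iii), given $e$, let $e'$ be the kernel projection of $(1-e)k$. Left and right supports have the same trace, so $\tau(1-e')\le\tau(1-e)$. Since $ke'=eke'$, an inequality $\pm eye\le\lambda ese$ implies $\pm e'k^*yke'\le\lambda e'k^*ske'$.

For $v=p$, part (iv) follows by taking $e=1_{[0,\lambda]}(|x|)$. The general case follows from (iii) with $k=v^{1/2}$.

In (v), necessity is clear. Conversely, let $\eps>0$. Choose $L_1<L_2<\cdots$ so that the supremum defining $\nu_{1/j}$ is less than $2^{-j}\eps$ at $L=L_j$. Choose $e_j$ with $\tau(1-e_j)<2^{-j}\eps$ and $\pm e_jy_ne_j\le j^{-1}e_js_ne_j$ for $L_j\le n\le L_{j+1}$. Then $e=\bigwedge_je_j$ satisfies \eqref{eq:littleo}.
\end{proof}

Thus the usual rules are valid. The classes $o(s_n)$ and $O(s_n)$ are real vector spaces. If $y_n=o(s_n)$ and $s_n=O(s_n')$, then $y_n=o(s_n')$. If $s_n'\ge0$ and $s_n'-s_n=o(s_n)$, then $s_n'=O(s_n)$ and $s_n=O(s_n')$, as one sees by taking $\lambda=1/2$.

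\section{A maximal inequality and a sweeping lemma}\label{sec:max}

The first two lemmas do not use a trace. In them, $T$ is a positive contraction of the predual of any von Neumann algebra $\M$.

The first is Hopf's lemma on a finite interval. Noncommutative maximal lemmas of this kind go back to \cite{Ye,Go}. We adapt Garsia's argument \cite{Ga}. The sequence $u_m$ in the proof need not increase, so the index $m$ has to be selected.

\begin{lemma}\label{lem:hopf}
Let $\psi\in\M_*$ be hermitian, $R\ge1$ and $\eta>0$. There is a projection $e$ such that $\psi(1-e)\ge-\eta$ and $S_n\psi\le0$ on $(e\M e)_+$ for $1\le n\le R$.
\end{lemma}

\begin{proof}
Put $u_0=0$ and $u_{m+1}=(\psi+Tu_m)^+$, the positive part in the Jordan decomposition. Let $p_m$ be the support of $u_m$. Since $S_0=0$ and $S_{n+1}\psi=\psi+TS_n\psi$, induction gives $u_m\ge S_n\psi$ for $0\le n\le m$. Moreover,
\[
\norm{u_{m+1}}=(\psi+Tu_m)(p_{m+1})\le\psi(p_{m+1})+\norm{u_m}.
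\]
The norms are nonnegative, so $\psi(p_m)\ge-\eta$ for some $m\ge R$. Take $e=1-p_m$. Then $S_n\psi(a)\le u_m(a)=0$ for $a\in(e\M e)_+$ and $n\le R$.
\end{proof}

The second lemma is a dual substitute for the filling scheme, in the spirit of Rost \cite{Ro}.

\begin{lemma}\label{lem:sweep}
Let $\kappa\in\M_+$, let $\psi\in\M_*$ be hermitian, and let $\eta>0$. Suppose that $|\psi(a)|<\eta/2$ whenever $0\le a\le\kappa$ and $Pa\ge a$. Then there are $\rho,r\in\M_*^+$ with $r(\kappa)<\eta$ and
\[
\pm S_n\psi\le\rho+S_nr\qquad(n\ge1).
\]
\end{lemma}

\begin{proof}
For hermitian $\theta\in\M_*$ put
\[
\pi(\theta)=\inf\{r(\kappa):\ \rho,r\in\M_*^+,\ \theta\le\rho-T\rho+r\}.
\]
This functional is sublinear, and $0\le\pi(\theta)\le\norm\kappa\norm\theta$. By the Hahn--Banach theorem there is a self-adjoint $a\in\M$ with $\theta(a)\le\pi(\theta)$ for all $\theta$ and $\psi(a)=\pi(\psi)$.

For $\rho\ge0$ we have $\pi(-\rho)=0$, $\pi(\rho)\le\rho(\kappa)$ and $\pi(\rho-T\rho)=0$. Hence $0\le a\le\kappa$ and $Pa\ge a$, so $\pi(\psi)<\eta/2$. The same holds for $-\psi$. We obtain $\pm\psi\le\rho_\pm-T\rho_\pm+r_\pm$ with $r_\pm(\kappa)<\eta/2$. Applying $S_n$ and dropping the term $-T^n\rho_\pm$ gives $\pm S_n\psi\le\rho_\pm+S_nr_\pm$. Take $\rho=\rho_++\rho_-$ and $r=r_++r_-$.
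\end{proof}

We return to the finite case. Doob's transform turns Lemma~\ref{lem:hopf} into a weighted inequality.

\begin{proposition}\label{prop:max}
Let $\kappa\in\M_+$ have support $1$ and satisfy $P\kappa\le\kappa$. For every $\eps>0$ there is $\eta>0$ such that
\[
\nu_\lambda(S_nr\,|\,\sigma_n)\le\eps\qquad\text{whenever } r\in L_1(\M)_+ \text{ and } \tau(\kappa r)\le\eta\lambda .
\]
In particular, $S_nr=O(\sigma_n)$ for every $r\in L_1(\M)_+$.
\end{proposition}

\begin{proof}
Put $P'(a)=\kappa^{-1/2}P(\kappa^{1/2}a\kappa^{1/2})\kappa^{-1/2}$. This map is positive and $P'1\le1$, so it is a contraction of $\M$. For $x\in L_1(\M)$,
\[
\tau\big(\kappa^{1/2}x\kappa^{1/2}P'(a)\big)=\tau\big(\kappa^{1/2}T(x)\kappa^{1/2}a\big).
\]
The space $\kappa^{1/2}L_1(\M)\kappa^{1/2}$ is dense in $L_1(\M)$. Hence $P'$ is the adjoint of a positive contraction $T'$ with $T'(\kappa^{1/2}x\kappa^{1/2})=\kappa^{1/2}T(x)\kappa^{1/2}$.

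The operator $g'=\kappa^{1/2}g\kappa^{1/2}$ has support $1$. Choose $t>0$ with $\tau(1_{[0,t]}(g'))\le\eps/2$, and put $\eta=t\eps/4$. Apply Lemma~\ref{lem:hopf} to $T'$ and $\psi=\kappa^{1/2}(r-\lambda g)\kappa^{1/2}$, with tolerance $\eta\lambda$. For each $R$ we get a projection $e$ such that
\[
e\kappa^{1/2}(S_nr)\kappa^{1/2}e\le\lambda\,e\kappa^{1/2}\sigma_n\kappa^{1/2}e\quad(n\le R),\qquad \tau(g'(1-e))\le2\eta .
\]
Since $1\le1_{[0,t]}(g')+g'/t$, we have $\tau(1-e)\le\eps$. Now apply Proposition~\ref{prop:calc}(iii) with $k=\kappa^{-1/2}$. The last assertion is the case $\kappa=1$.
\end{proof}

\section{The conservative and dissipative parts}\label{sec:hopf}

\subsection{The decomposition}\label{sub:dec}
In this subsection $\M$ is any von Neumann algebra with a faithful normal state. The decomposition below, and the use of $\phi(t)=t/(1+t)$, come from the potential theory of quantum Markov maps \cite{FR,GK}. We include proofs because our maps are only positive.

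Let
\[
\mathfrak p=\Big\{a\in\M_+:\ \sup_n\Big\|\sum_{j<n}P^ja\Big\|<\infty\Big\}.
\]
This cone is stable under $P$. Let $D$ be the supremum of the supports of its elements, and put $C=1-D$. The supremum is attained along a sequence. Summing that sequence with small positive coefficients, we find $w\in\mathfrak p$ with support $D$.

If $b\ge0$ and $Pb\le b$, then $b-Pb\in\mathfrak p$. Conversely, $b=\sum_jP^jw$ satisfies $b-Pb=w$. Hence $T$ is conservative if and only if $D=0$.

If $\rho\in\M_*^+$ is supported by $C$, then $T\rho(w)=\rho(Pw)=0$, so $T\rho$ is supported by $C$ as well. Thus $T$ restricts to $(C\M C)_*$. The adjoint $Q$ of this restriction satisfies
\begin{equation}\label{eq:Q}
Q(CaC)=CP(a)C,\qquad a\in\M .
\end{equation}
Since $1-P1\in\mathfrak p$, we have $Q(C)=C$.

\begin{lemma}\label{lem:rec}
Let $a\in\M_+$ and $\rho\in\M_*^+$ satisfy $\sum_j\rho(P^ja)<\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
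\item If $\rho$ is supported by $C$, then $\rho(a)=0$.
\item If $\rho$ is faithful, then $a\in D\M D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $G_n=\sum_{j<n}P^ja$. The operators $\phi(G_n)$ increase to some $b\le1$, and $b\ge a/(1+\norm a)$. By \eqref{eq:choi},
\[
P\phi(G_n)\le\phi(PG_n)\le\phi(G_{n+1}),
\]
so $Pb\le b$. Write $b=b_\infty+\sum_jP^j(b-Pb)$, where $b_\infty=\lim_mP^mb$. The sum lies in $D\M D$. Since $\phi(t)\le t$,
\[
\rho(b_\infty)\le\rho(P^mb)\le\sum_{j\ge m}\rho(P^ja)\longrightarrow0 .
\]
In case (i) we get $\rho(b)=0$. In case (ii) we get $b_\infty=0$, so $b\in D\M D$. Both conclusions pass from $b$ to $a$.
\end{proof}

\subsection{The invariant Jordan algebra}
Again let $\M$ be finite. Put
\[
\N=\{a=a^*\in C\M C:\ Qa=a\}.
\]
If $a=a^*\in C\M C$ and $d=Qa-a\ge0$, then $\sum_j\tau(CP^jd)=\sum_j\tau(Q^jd)\le2\norm a$. Lemma~\ref{lem:rec}(i) gives $d=0$. Thus
\begin{equation}\label{eq:sub}
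Qa\ge a\quad\Longrightarrow\quad a\in\N .
\end{equation}
By Kadison's inequality and \eqref{eq:sub}, the space $\N$ is closed under squares. It is therefore a $\sigma$-weakly closed Jordan algebra with unit $C$, for the product $a\circ x=(ax+xa)/2$.

The following argument is standard; see \cite{St}. Let $a\in\N$ and $x=x^*\in C\M C$. For all real $t$,
\[
0\le Q((a+tx)^2)-Q(a+tx)^2=2t\big(Q(a\circ x)-a\circ Qx\big)+t^2\big(Q(x^2)-Q(x)^2\big).
\]
Hence $Q(a\circ x)=a\circ Qx$. Since $axa=2a\circ(a\circ x)-a^2\circ x$, duality gives
\begin{equation}\label{eq:module}
T(axa)=aT(x)a,\qquad a\in\N,\quad x\in L_1(C\M C).
\end{equation}
If $p\in\N$ is a projection, then $0\le Pp\le1$ and $pP(p)p=p$. This forces $(1-Pp)p=0$, so
\begin{equation}\label{eq:Pp}
Pp\ge p .
\end{equation}

Let $\overline\N$ be the closure of $\N$ in measure. It is closed under $(x,y)\mapsto xyx$. If $x_i\in\N$ and $x_i\to x$ in measure, then the resolvents converge in measure. Hence $\theta(x_i)\to\theta(x)$ in measure, and so $\sigma$-weakly, for every real $\theta\in C_0(\mathbb R)$. It follows that the spectral projections of $x$ in $C\M C$ belong to $\N$, and that all real Borel functions of $x$ belong to $\overline\N$. In particular, an element $y\in\overline\N\cap L_1$ is positive as soon as $\tau(yp)\ge0$ for all projections $p\in\N$, and
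\[
\norm y_1=\sup\{\tau(ya):a\in\N,\ \norm a\le1\}.
\]
Consequently, the orthogonal projection of the self-adjoint part of $L_2(C\M C)$ onto the closure of $\N$ extends to a positive $L_1$-contraction $E$. It takes values in $\overline\N\cap L_1$, and $\tau(E(x)a)=\tau(xa)$ for $a\in\N$.

For $f\in L_1(\M)_+$ put $f_m=E(C(T^mf)C)$. For a projection $p\in\N$, the numbers $\tau(f_mp)=\tau(fP^mp)$ increase with $m$, by \eqref{eq:Pp}. So $f_m$ is increasing and bounded in $L_1$, and we may define
\begin{equation}\label{eq:hat}
\widehat f=\lim_{m\to\infty}f_m\in\overline\N\cap L_1(\M)_+ ,
\end{equation}
the limit being in norm. Clearly $\widehat{Tf}=\widehat f$. The operator $\widehat g$ has support $C$, because its kernel projection $p\in\N$ satisfies $\tau(gp)\le\tau(\widehat gp)=0$.

\begin{lemma}\label{lem:exact}
The operator $h_C=q(\widehat f,\widehat g)$ satisfies $S_n\widehat f=h_C(S_n\widehat g)h_C$ for all $n$.
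\end{lemma}

\begin{proof}
We have $h_C\in\overline\N$ and $h_C\widehat gh_C=\widehat f$. Let $p_t\in\N$ be the spectral projection of $h_C$ for $[0,t]$, and put $h_t=h_Cp_t\in\N$. By \eqref{eq:module},
\[
p_t(S_n\widehat f\,)p_t=S_n(p_t\widehat fp_t)=S_n(h_t\widehat gh_t)=h_t(S_n\widehat g)h_t .
\]
Let $t\to\infty$.
\end{proof}

\section{The ratio on the conservative part}\label{sec:cons}

\subsection{Additive sequences}

\begin{lemma}\label{lem:const}
Every self-adjoint $u\in L_0(C\M C)$ satisfies $u=o(C\sigma_nC)$.
\end{lemma}

\begin{proof}
Since $u=O(C)$, it suffices to treat $u=C$. Fix $K>0$, and let $q_n\le C$ be the spectral projection of $C\sigma_nC$ for $[0,K]$. For $m\le n$ we have $\tau(\sigma_mq_n)\le\tau(\sigma_nq_n)\le K$. Hence every $\sigma$-weak cluster point $a$ of $(q_n)$ satisfies $\sum_j\tau(gP^ja)\le K$. By Lemma~\ref{lem:rec}(ii), $a\in C\M C\cap D\M D=\{0\}$. So $\tau(q_n)\to0$.

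With $e=1-q_L$ we have $eCe\le K^{-1}eC\sigma_nCe$ for all $n\ge L$. Thus $\nu_{1/K}(C\,|\,C\sigma_nC)=0$ for every $K$.
\end{proof}

\begin{proposition}\label{prop:cons}
For $f\in L_1(\M)_+$,
\[
C(S_nf)C=S_n\widehat f+o(C\sigma_nC)\qquad\text{and}\qquad C(T^nf)C=o(C\sigma_nC).
\]
\end{proposition}

\begin{proof}
\textbf{The weight.} By \eqref{eq:Pp}, the operators $P^mC$ increase to a fixed point $C_\infty$ of $P$ with $C\le C_\infty\le1$. Put
\[
\kappa=C_\infty+\sum_{j\ge0}P^jw .
\]
Then $P\kappa\le\kappa$. Since $\kappa\ge C+w$, it has support $1$. Moreover $\kappa=C+D\kappa D$, and
\begin{equation}\label{eq:decay}
P^m(D\kappa D)=C_\infty-P^mC+\sum_{j\ge m}P^jw\ \downarrow\ 0 .
\end{equation}

\textbf{Testing against subinvariant elements.} Put $\omega=f-\widehat f$. Let $0\le a\le\kappa$ and $Pa\ge a$. Then $0\le CaC\le C$, and $CaC\in\N$ by \eqref{eq:Q} and \eqref{eq:sub}. Hence
\[
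\big|\tau\big((T^m\omega)\,CaC\big)\big|=\big|\tau\big((f_m-\widehat f\,)\,CaC\big)\big|\le\norm{f_m-\widehat f\,}_1 .
\]
By \eqref{eq:off}, we have $\pm(a-CaC)\le tC+(1+t^{-1})D\kappa D$ for every $t>0$. Therefore
\[
\big|\tau\big((T^m\omega)a\big)\big|\le\norm{f_m-\widehat f\,}_1+t\norm{f+\widehat f\,}_1+(1+t^{-1})\,\tau\big((f+\widehat f\,)P^m(D\kappa D)\big).
\]
By \eqref{eq:hat} and \eqref{eq:decay}, the left side tends to zero as $m\to\infty$, uniformly in $a$.

\textbf{Sweeping.} Fix $\lambda,\eps>0$, and let $\eta$ be given by Proposition~\ref{prop:max}. For a large $m$, Lemma~\ref{lem:sweep} applies to $T^m\omega$. It gives $\rho,r\in L_1(\M)_+$ with $\tau(\kappa r)\le\eta\lambda$ and $\pm S_nT^m\omega\le\rho+S_nr$ for all $n$. Since $S_n\omega=S_m\omega+S_{n-m}T^m\omega$, we obtain
\[
\pm S_n\omega\le u+S_nr\quad(n>m),\qquad\text{where } u=S_m(f+\widehat f\,)+\rho .
\]
Now compress by $C$. Proposition~\ref{prop:calc}(i)--(iii), Lemma~\ref{lem:const} and Proposition~\ref{prop:max} give
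\[
\nu_{2\lambda}\big(C(S_n\omega)C\,\big|\,C\sigma_nC\big)\le\nu_\lambda(CuC\,|\,C\sigma_nC)+\nu_\lambda(S_nr\,|\,\sigma_n)\le\eps .
\]
Here $\lambda$ and $\eps$ are arbitrary, and $S_n\widehat f$ is supported by $C$. This proves the first assertion.

The second follows from the first and Lemma~\ref{lem:const}, because $T^nf=f-S_nf+S_n(Tf)$ and $\widehat{Tf}=\widehat f$.
\end{proof}

\subsection{Superadditive sequences}
We dominate a superadditive sequence by an additive one with the same mean, following the classical construction in \cite{AS}.

\begin{proposition}\label{prop:super}
Under the hypotheses of Theorem~\ref{thm:super}, there is $f\in L_1(\M)_+$ such that $F_n\le S_nf$ for all $n$ and $CF_nC=S_n\widehat f+o(C\sigma_nC)$.
\end{proposition}

\begin{proof}
\textbf{The dominant.} Put $F_0=0$, $\gamma=\sup_n\tau(F_n)/n$, and
\[
x_m=\frac1m\sum_{i=1}^m(F_i-TF_{i-1})\ge0 .
\]
Then $\tau(x_m)=\tau(F_m)/m\le\gamma$. For $n\le m$,
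\[
mS_nx_m=S_nF_m+\sum_{i=1}^{m-1}F_i-\sum_{i=1}^{m-1}T^nF_i .
\]
In the last sum, use $T^nF_i\le F_{n+i}-F_n$ for $i\le m-n$, and $T^nF_i\le T^{n-m+i}F_m$ for $i>m-n$. This gives
\[
mS_nx_m\ge\sum_{i=1}^nF_i+(m-n)F_n\ge(m-n)F_n .
\]
Let $\xi_0\in\M^*_+$ be a weak$^*$ cluster point of $(x_m)$. Then $\norm{\xi_0}\le\gamma$ and $F_n\le\sum_{j<n}(P^*)^j\xi_0$, where $P^*:\M^*\to\M^*$ extends $T$.

Taking the normal part of a functional is a positive linear projection of $\M^*$ onto $\M_*$ \cite[Section~III.2]{Ta}. Recursively, let $d_i$ be the normal part of $\xi_i$, and put $\xi_{i+1}=P^*(\xi_i-d_i)$. Then $\norm{\xi_{i+1}}\le\norm{\xi_i}-\norm{d_i}$, so $f=\sum_id_i\in L_1(\M)_+$ satisfies $\tau(f)\le\gamma$. By induction,
\[
(P^*)^j\xi_0=\sum_{i<j}T^{j-i}d_i+\xi_j .
\]
Taking normal parts, we get $F_n\le\sum_{j<n}\sum_{i\le j}T^{j-i}d_i\le S_nf$.

\textbf{The error.} Fix $k$ and put $r=(S_kf-F_k)/k\ge0$. Then $\tau(r)\le\gamma-\tau(F_k)/k$, which can be made arbitrarily small by the choice of $k$. Let $n\ge2k$. For $0\le i<k$, superadditivity and positivity give
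\[
F_n\ge\sum_{\substack{0\le j\le n-k\\ j\equiv i\ (\mathrm{mod}\ k)}}T^jF_k .
\]
Averaging over $i$ yields
\[
F_n\ge\frac1kS_{n-k+1}F_k=\frac1kS_{n-k+1}S_kf-S_{n-k+1}r\ge\sum_{j=k-1}^{n-k}T^jf-S_nr .
\]
Hence
\[
0\le S_nf-F_n\le S_kf+T^{n-k}S_kf+S_nr .
\]
After compression by $C$, the first two terms on the right are $o(C\sigma_nC)$, by Lemma~\ref{lem:const}, Proposition~\ref{prop:cons} and $\sigma_{n-k}\le\sigma_n$. The third is controlled by Proposition~\ref{prop:max} with $\kappa=1$. Letting $\tau(r)\to0$, we get $C(S_nf-F_n)C=o(C\sigma_nC)$. Proposition~\ref{prop:cons} finishes the proof.
\end{proof}

\section{Gluing the two parts}\label{sec:glue}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:super}]
For Theorem~\ref{thm:main}, put $F_n=S_nf$. For Theorem~\ref{thm:super}, take $f$ from Proposition~\ref{prop:super}. In both cases $(F_n)$ is increasing, and
\begin{equation}\label{eq:hyp}
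0\le F_n\le S_nf,\qquad CF_nC=S_n\widehat f+o(C\sigma_nC).
\end{equation}
The same holds for $\sigma_n$ and $g$ in place of $F_n$ and $f$.

\textbf{The dissipative corner.} The sequence $w^{1/2}F_nw^{1/2}$ increases, and its traces are at most $\tau(f\sum_jP^jw)<\infty$. It therefore converges in $L_1$. Multiplying on both sides by $w^{-1/2}$, we see that $DF_nD$ increases to some $F_\infty\in L_0(D\M D)$, in measure. Likewise $D\sigma_nD$ increases to some $\sigma_\infty\ge DgD$, which has support $D$. Define
\begin{equation}\label{eq:h}
h=q(\widehat f,\widehat g)+q(F_\infty,\sigma_\infty).
\end{equation}

\textbf{The off-diagonal corners.} Put $\widetilde\sigma_n=C\sigma_nC+\sigma_\infty$. We claim that
\begin{equation}\label{eq:diag}
y_n:=F_n-CF_nC-F_\infty=o(\widetilde\sigma_n).
\end{equation}
Fix $L$ and $0<t\le1$, and put $z_L=F_\infty-DF_LD$. For $n\ge L$, apply \eqref{eq:off} to $F_L$ with parameter $1/t$, and to $F_n-F_L$ with parameter $t$. Since $0\le F_\infty-DF_nD\le z_L$, we obtain
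\[
\pm y_n\le t\,(CF_nC+F_\infty)+t^{-1}CF_LC+2t^{-1}z_L .
\]
The middle term is $o(\widetilde\sigma_n)$ by Lemma~\ref{lem:const}. Hence
\[
\nu_{3\lambda}(y_n|\widetilde\sigma_n)\le\nu_{\lambda/t}(CF_nC+F_\infty\,|\,\widetilde\sigma_n)+\nu_{\lambda t/2}(z_L\,|\,\sigma_\infty).
\]
As $L\to\infty$, we have $z_L\to0$ in measure, so the last term tends to zero by Proposition~\ref{prop:calc}(iv). Also $CF_nC+F_\infty=O(\widetilde\sigma_n)$, by Proposition~\ref{prop:max} and Proposition~\ref{prop:calc}(iii),(iv). Letting $t\to0$ proves \eqref{eq:diag}.

\textbf{Conclusion.} Put $s_n=S_n\widehat g+\sigma_\infty$. By \eqref{eq:hyp} and \eqref{eq:diag}, applied to both $F_n$ and $\sigma_n$,
\begin{equation}\label{eq:three}
F_n=S_n\widehat f+F_\infty+o(\widetilde\sigma_n),\qquad
\sigma_n=\widetilde\sigma_n+o(\widetilde\sigma_n),\qquad
s_n=\widetilde\sigma_n+o(\widetilde\sigma_n).
\end{equation}
Thus $\widetilde\sigma_n=O(\sigma_n)$, $\widetilde\sigma_n=O(s_n)$ and $\sigma_n-s_n=o(s_n)$. By Proposition~\ref{prop:calc}(iii),
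\[
h\sigma_nh-hs_nh=o(hs_nh).
\]
Lemma~\ref{lem:exact} gives $hs_nh=S_n\widehat f+F_\infty$, and this is $O(\widetilde\sigma_n)$ by Proposition~\ref{prop:max} and Proposition~\ref{prop:calc}(iii),(iv). Together with the first relation in \eqref{eq:three}, this shows that $F_n-h\sigma_nh$ is $o(\widetilde\sigma_n)$, and hence $o(\sigma_n)$. This proves \eqref{eq:main} and Theorem~\ref{thm:super}.

Finally, suppose that $T$ is conservative and ergodic. Then $C=1$, $P1=1$ and $\N=\mathbb R1$. So $\widehat f=\tau(f)1$, $\widehat g=\tau(g)1$ and $h^2=\tau(f)/\tau(g)$. For a projection $e$, the operator $e\sigma_ne$ has support $e$. Multiplying \eqref{eq:littleo} on both sides by $(e\sigma_ne)^{-1/2}$ gives \eqref{eq:ergodic}.
\end{proof}

\section{Algebras without a trace and recent preprints}\label{sec:last}

The trace was needed to intersect projections. In the conservative case this can be avoided by collecting all the errors in a single small functional. This gives an estimate on the whole positive cone.

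\begin{theorem}\label{thm:general}
Let $\M$ be a von Neumann algebra with a faithful normal state $\varphi$, and let $T$ be a conservative positive contraction of $\M_*$. Let $\omega\in\M_*$ be hermitian and vanish at every fixed point of $P$. For every $\eps>0$ there are $\chi\in\M_*^+$ with $\norm\chi<\eps$, and integers $n_1<n_2<\cdots$, such that
\begin{equation}\label{eq:reg}
|S_n\omega(a)|\le2^{-j}\,S_n(\varphi+\chi)(a)\qquad(a\in\M_+,\ n\ge n_j).
\end{equation}
For every $R$ there is a projection $e$ with $\varphi(1-e)\le\eps$ and
\begin{equation}\label{eq:horizon}
|S_n\omega(a)|\le2^{1-j}\,S_n\varphi(a)\qquad(a\in(e\M e)_+,\ n_j\le n\le R).
\end{equation}
If $\M=B(H)$, one projection $e$ serves for all $R$.
\end{theorem}

\begin{proof}
We have $P1=1$. If $0\le a\le1$ and $Pa\ge a$, then $1-a$ is fixed by $P$, so $\omega(a)=0$. Lemma~\ref{lem:sweep} with $\kappa=1$ gives $\rho_j,r_j\ge0$ with $\norm{r_j}<4^{-j}\eps/2$ and $\pm S_n\omega\le\rho_j+S_nr_j$ for all $n$.

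For fixed $j$, the norms $\norm{(\rho_j-2^{-j}S_n\varphi)^+}$ decrease to zero. Otherwise, for some $c>0$, the decreasing $\sigma$-weakly compact sets
\[
\{0\le a\le1:\ \rho_j(a)-2^{-j}S_n\varphi(a)\ge c\}
\]
would have a common point $a$. Then $a\ne0$ and $\sum_i\varphi(P^ia)<\infty$. This contradicts Lemma~\ref{lem:rec}(ii), since $D=0$.

Choose increasing $n_j$ so that $r_j'=(\rho_j-2^{-j}S_{n_j}\varphi)^+$ has norm less than $4^{-j}\eps/2$. For $n\ge n_j$,
\[
\pm S_n\omega\le2^{-j}S_n\varphi+S_n(r_j+r_j').
\]
Thus $\chi=\sum_j2^j(r_j+r_j')$ satisfies \eqref{eq:reg}.

Apply Lemma~\ref{lem:hopf} to $\psi=\chi-\varphi$ with $\eta=\eps-\norm\chi$. We get a projection $e_R$ with $\varphi(1-e_R)\le\eps$ and $S_n\chi\le S_n\varphi$ on $(e_R\M e_R)_+$ for $n\le R$. This gives \eqref{eq:horizon}.

Now let $\M=B(H)$, and let $e_R\to z$ weakly along a subsequence. Each $S_n\psi$ is a trace class operator, hence compact. So for $\zeta\in H$,
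\[
\langle(S_n\psi)z\zeta,z\zeta\rangle=\lim_R\langle(S_n\psi)e_R\zeta,e_R\zeta\rangle\le0 .
\]
The support $e$ of $z$ therefore satisfies $e(S_n\psi)e\le0$ for all $n$, and $\varphi(1-e)\le\varphi(1-z)\le\eps$.
\end{proof}

For example, let $T$ be a conservative ergodic quantum channel on a separable Hilbert space $H$, with or without a stationary state. Let $\rho$ be any normal state, and take $\omega=\rho-\varphi$. Then
\[
\frac{\sum_{j<n}T^j\rho(a)}{\sum_{j<n}T^j\varphi(a)}\longrightarrow1
\]
uniformly over nonzero $a\in(eB(H)e)_+$, where $\varphi(1-e)$ is as small as we please. This is a quantum form of Doeblin's ratio limit theorem for recurrent Markov chains.

\begin{remark}
The closest recent results all have the denominator $n$. Bikram and Saha study b.a.u.\ convergence in the predual for state-preserving actions, comparing compressed functionals with the invariant state; see \cite{BHKS} and the references there. Our relation \eqref{eq:littleo} is of the same kind, with a moving denominator. O'Brien \cite{OB} treats admissible processes for Dunford--Schwartz operators. The maximal inequality of \cite{Ak} concerns $p>1$.

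There is no conflict with the counterexample of \cite{GMR}. There a martingale is followed by a conditional expectation, and exceptional projections do not survive that operation. In our proof they are only intersected, or moved by one fixed measurable operator.
\end{remark}

\begin{remark}
We leave two questions open. First, for algebras of type $\mathrm{II}_\infty$ or $\mathrm{III}$, we do not know whether the projection in \eqref{eq:horizon} can be chosen independently of $R$.

Second, in \eqref{eq:ergodic} we compress before dividing. The uncompressed quotients $\sigma_n^{-1/2}(S_nf)\sigma_n^{-1/2}$ then converge in measure to $\tau(f)/\tau(g)$. To see this, apply the proof of Proposition~\ref{prop:calc}(iii) for each $n$ with $k=\sigma_n^{-1/2}$. We do not know whether these quotients converge b.a.u.
\end{remark}

\end{document}
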